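\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{oldtheorem}{Theorem}
\renewcommand{\theoldtheorem}{\Alph{oldtheorem}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\Ha}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{\bf Convex bodies with reflection-symmetric sections}
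\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\geq3$, we determine the convex bodies in $\Rn$ all of whose hyperplane sections have a hyperplane of affine symmetry, and those all of whose hyperplane sections have an axis of affine symmetry. Up to affine maps, the former are the bodies invariant under the rotations about a subspace of codimension two, and the latter are the bodies invariant under $SO(j)\times SO(n-j)$ for some $j$. We also solve both problems for orthogonal symmetries. This settles the affine and higher-dimensional versions of a conjecture of K.~Bezdek for these two types of symmetry. For axes of symmetry and $n\geq4$, the expected list of bodies turns out to be incomplete. No regularity is assumed. The results follow from an extension theorem: every convex body has a hyperplane section all of whose symmetries of these two types extend to the body.
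\end{abstract}

\section{Introduction}

We work in $\Rn$, $n\geq 3$, with scalar product $\ip{\cdot}{\cdot}$ and unit ball $B_2^n$. The interior and the boundary of a set $A$ are written $\inte A$ and $\bd A$, and $\Ha^s$ is the $s$-dimensional Hausdorff measure. By a {\it section} of a convex body $K$ we always mean its intersection with a flat that meets $\inte K$. For a subspace $E$, the groups $O(E)$ and $SO(E)$ act trivially on $E^\perp$.

A {\it $k$-reflection} of an $m$-dimensional convex body is an affine involution of its affine hull that preserves the body and whose fixed points form a $k$-dimensional flat. The $(-1)$-eigenspace of its linear part is its {\it direction space}. We speak of an {\it axial reflection} if $k=1$, of a {\it mirror reflection} if $k=m-1$, and of an {\it orthogonal} reflection if the map is an isometry. A {\it body of $k$-revolution} is a convex body invariant under all isometries that fix some $k$-dimensional flat pointwise. A {\it body of double revolution} is a translate of a convex body invariant under $SO(E)\times SO(E^\perp)$, where $1\leq\dim E\leq n-1$. For $\dim E=1$, this is just a body of $1$-revolution. An {\it affine} body of either kind is an affine image of such a body.

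K.~Bezdek conjectured that a convex body in $\R^3$, all of whose plane sections have an axis of symmetry, is an ellipsoid or a body of revolution. We refer to \cite{AZ} for the history of this conjecture and of its affine version. In general dimension, the question reads as follows.

\begin{problem}\label{prob}
Let $0\leq k\leq n-2$ and let $K$ be a convex body in $\Rn$, every hyperplane section of which has a $k$-reflection. Must $K$ be an affine body of $k$-revolution? If the reflections are orthogonal, must $K$ be an ellipsoid or a body of $k$-revolution?
\end{problem}

The orthogonal hypotheses with $k=1$ and $k=n-2$ were proposed as higher-dimensional forms of Bezdek's condition by Alfonseca, Cordier, Jer\'onimo-Castro and Morales-Amaya \cite{ACJM}. For general $k$, the question is due to Alfonseca and Zawalski \cite{AZ}, who ask it even for the sections through one point that is not a center of $K$. The case $k=0$ is classical \cite{Br,Bu}.

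\begin{oldtheorem}\label{thm-old}
A convex body in $\Rn$, $n\geq3$, whose hyperplane sections are all centrally symmetric is an ellipsoid.
\end{oldtheorem}

For $k\geq1$, the literature contains partial results. Montejano \cite{Mo} showed that a body satisfying Bezdek's hypothesis has a circular section through each interior point. Jer\'onimo-Castro, Montejano and Morales-Amaya \cite{JMM} treated strictly convex bodies for which the axes meet a fixed line. Other results under additional hypotheses appear in \cite{ABM,ACJM,MA}. In all dimensions, Alfonseca and Zawalski \cite{AZ} obtained positive answers when the fixed flats pass through a common point and the direction spaces lie in a common subspace of codimension $k$. Zawalski \cite{Za} treated smooth origin-symmetric bodies whose central sections have a full group of affine rotations. We assume nothing about the position of the reflections or about the boundary of $K$.

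\begin{theorem}\label{thm-axis}
Let $K$ be a convex body in $\Rn$, $n\geq3$.
\begin{enumerate}[i)]
\item Every hyperplane section of $K$ has an axial reflection if and only if $K$ is an affine body of double revolution.
\item Every hyperplane section of $K$ has an orthogonal axial reflection if and only if $K$ is an ellipsoid or a body of double revolution.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm-mirror}
Let $K$ be a convex body in $\Rn$ and let $2\leq m\leq n-1$.
\begin{enumerate}[i)]
\item Every $m$-dimensional section of $K$ has a mirror reflection if and only if $K$ is an affine body of $(m-1)$-revolution.
\item Every $m$-dimensional section of $K$ has an orthogonal mirror reflection if and only if $K$ is an ellipsoid or a body of $(m-1)$-revolution.
\end{enumerate}
\end{theorem}

Together with Theorem \ref{thm-old} and Example \ref{ex-1} below, Theorem \ref{thm-mirror} answers Problem \ref{prob} for all $n$ and $k$: both questions have an affirmative answer if $k=0$ or $k=n-2$, and a negative one otherwise. The two three-dimensional conjectures correspond to $n=3$, $k=1$.

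Both theorems are consequences of the following statement about arbitrary convex bodies.

\begin{theorem}\label{thm-main}
For every convex body $K$ in $\Rn$, $n\geq3$, there is a non-empty open set $\cU$ of hyperplanes meeting $\inte K$ with the following property. If $H\in\cU$ and $k\in\{1,n-2\}$, then every $k$-reflection of $K\cap H$ is the restriction of a $(k+1)$-reflection of $K$ with the same direction space.
\end{theorem}

Our use of second moments was suggested by the work of Purnaras and Saroglou \cite{PS}, which localizes a theorem of \cite{MRS}. There, a condition on the second moments of the sections is turned into a differential identity, valid almost everywhere in an open set of directions, and absolute continuity replaces smoothness when the identity is integrated. A single reflection puts no affine restriction on second moments, so the theorems of \cite{PS} do not apply here. Instead, we use the second moments to bring all sections to isotropic position. In this position the symmetries depend on the hyperplane in a Lipschitz way, however rough $K$ may be, and we too integrate an identity valid almost everywhere. The idea of differentiating affine equivalences between sections, in order to obtain polynomial vector fields tangent to a section, was used by Ivanov, Mamaev and Nordskova \cite{IMN} for Banach's isometric subspace problem.

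The next two examples show the limits of the statements above.

\begin{example}\label{ex-1}
Let $1\leq k\leq n-3$ and $K=B_2^2\times B_2^{n-k-1}\times[-1,1]^{k-1}$. Given a hyperplane $H$ with normal $(u_1,u_2,u_3)$, choose one-dimensional subspaces $l_1\ni u_1$, $l_2\ni u_2$ of the first two factors. The orthogonal reflection in $l_1\times l_2\times\R^{k-1}$ preserves $K$ and $H$, and induces a $k$-reflection of $K\cap H$. However, $K$ is not an affine body of $k$-revolution. Otherwise, its set of extreme points would contain a topological sphere of dimension $n-k-1$. By invariance of domain this is impossible, since the components of that set are copies of $\mathbb S^1\times\mathbb S^{n-k-2}$.
\end{example}

\begin{example}\label{ex-2}
In general, the set $\cU$ cannot be dense. If $K$ is a ball with a small cap cut off, then the sections that miss the cap are balls, and most of their mirror reflections do not extend to $K$.
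\end{example}

We do not know whether Theorem \ref{thm-main} holds for $2\leq k\leq n-3$, and we obtain no classification in that range. The restriction on $k$ is needed only in Subsection \ref{sub-first}. We also do not treat the case in which only the sections through one point are assumed symmetric.

Section 2 contains background material and two lemmas. Section 3 is devoted to Theorem \ref{thm-main}, from which Theorems \ref{thm-axis} and \ref{thm-mirror} are deduced in Section 4.

\section{Preliminaries and notation}

Our references are \cite{Sc} for convex bodies, \cite{Fe} for measure theory and \cite{Bre} for compact groups.

A convex body $K$ is {\it isotropic} if the uniform probability measure on $K$ has mean zero and identity covariance matrix. Every convex body has an isotropic affine image. The group $\Aut(K)$ of affine maps that preserve $K$ is a compact Lie group, and it lies in $O(n)$ if $K$ is isotropic. Recall that the orbits of a compact linear group are separated by its invariant polynomials.

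A point $w\in\bd K$ is {\it smooth} if $K$ has only one outer unit normal $n_K(w)$ at $w$. In that case,
\begin{equation}\label{eq-smooth}
\ip{n_K(w)}{w'-w}=o(|w'-w|),\qquad w'\in\bd K,\ w'\to w.
\end{equation}
The map $n_K$ is continuous on the set of smooth points, and $\Ha^{n-1}$-almost every boundary point is smooth. The latter is also true for unbounded convex sets with interior points.

By the Brunn--Minkowski theorem, the $(n-1)$-th root of the volume of parallel hyperplane sections of $K$ is concave. If it is constant on an interval, then the corresponding part of $K$ is a (possibly oblique) cylinder.

Let $\Sigma$ be any subset of a finite-dimensional vector space. By Lebesgue's density theorem for outer measure, almost every $a\in\Sigma$ has the following property: for every vector $b$, there are $t_j\downarrow0$ and $b_j\to b$ with $a+t_jb_j\in\Sigma$. We call such an $a$ a {\it thick point} of $\Sigma$.

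An affine vector field $X$ is {\it tangent} on a relatively open set $O\subseteq\bd K$ if $\ip{X(w)}{n_K(w)}=0$ at all smooth points $w\in O$. By continuity, it suffices to check this on a dense set of smooth points of $O$.

\begin{lemma}\label{l-flow}
Let $X$ be an affine vector field with flow $\phi_t$, which is tangent on $O$. Each $w\in O$ has an open neighbourhood $N$ in $\Rn$ such that $\phi_t(K\cap N)=K\cap\phi_t(N)$ for all small $|t|$. The fields tangent on all of $\bd K$ form the Lie algebra of $\Aut(K)$.
\end{lemma}

\begin{proof}
The distributional derivative of the indicator function $\mathbf 1_K$ along $X$ is the measure $-\ip{X}{n_K}\Ha^{n-1}|_{\bd K}$, which vanishes near $w$. Hence $\mathbf 1_K\circ\phi_t=\mathbf 1_K$ almost everywhere in a neighbourhood $N$ of $w$, for small $|t|$. Since $K$ and $\phi_{-t}K$ are the closures of their interiors, they coincide in $N$. If $O=\bd K$, the same argument gives $\phi_tK=K$. Conversely, if $\phi_tK=K$ for all $t$, then $X$ is tangent by (\ref{eq-smooth}).
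\end{proof}

Let $K$ be isotropic. A {\it block} of $K$ is a subspace $E$ of dimension at least two that is maximal with the property $SO(E)\subseteq\Aut(K)$. Then $O(E)\subseteq \Aut(K)$ as well, because the two groups have the same orbits. A {\it mirror direction} is a vector that spans the direction space of a mirror reflection. The next lemma is essentially known (cf.\ \cite{EP}).

\begin{lemma}\label{l-blocks}
Distinct blocks of an isotropic convex body are orthogonal. Its mirror directions are the non-zero vectors of the blocks and of finitely many further lines.
\end{lemma}

\begin{proof}
Identify skew-symmetric maps with bivectors, and write $\sigma_v$ for the orthogonal reflection in $v^\perp$. We first show that a mirror direction $v$ that is not orthogonal to a block $E$ lies in $E$. Take $e,f\in E$ with $\ip ev\neq0$, $\ip fv=0$ and $f\neq0$. The Lie algebra of $\Aut(K)$ contains $(\sigma_ve)\wedge f-e\wedge f$, hence $v\wedge f$. This element and $\mathfrak{so}(E)$ generate $\mathfrak{so}(E+\R v)$, so $v\in E$. If a block $E'$ is not orthogonal to $E$, it is spanned by vectors that are not orthogonal to $E$. Thus $E'=E$.

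Next, suppose that unit mirror directions $v_j\neq\pm v$ converge to $v$. Then $\sigma_{v_j}\sigma_v\in\Aut(K)$ is a rotation of $\spn\{v,v_j\}$ through a non-zero angle tending to $0$. Taking powers and limits, we find that $\Aut(K)$ contains all rotations of some plane through $v$. So $v$ lies in a block, and so does $v_j$ for large $j$. By compactness, only finitely many unit mirror directions lie outside the blocks.
\end{proof}

\section{Extending the reflections of a section}

We first show that, for almost every hyperplane in a suitable open set, the axial and mirror reflections of the section extend to $K$ to first order. We then integrate, and obtain symmetries of $K$ in a slab about the hyperplane. Finally, we locate hyperplanes for which these local symmetries are global.

\subsection{Isotropic frames}

Put $d=n-1$. Given a hyperplane $H_0$ that meets $\inte K$, choose coordinates $(\xi,z)\in\R^d\times\R$ with $0\in\inte K$ and $H_0=\{z=0\}$. For an affine function $a$ on $\R^d$, let $|a|=|a(0)|+|\nabla a|$ and
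$$H_a=\{z=a(\xi)\},\qquad L_a=\{\xi\in\R^d:(\xi,a(\xi))\in K\}.$$
Let $F$ be the gauge function of $K$. For small $a$, the function $F(\xi,a(\xi))$ is convex in $\xi$, at most $1/2$ at $\xi=0$, and Lipschitz in $a$ for bounded $\xi$. Therefore $a\mapsto L_a$ is Lipschitz near $0$ in the Hausdorff metric, and so is every moment of $L_a$.

\begin{lemma}\label{l-frames}
Every non-empty open set of hyperplanes meeting $\inte K$ contains a set $\{H_a:a\in\cB\}$, where $\cB$ is an open ball about $0$ in suitable coordinates, with the following property. There are a closed subgroup $G\subseteq O(d)$ and invertible affine maps $T_a$ of $\R^d$, with $T_a$ and $T_a^{-1}$ Lipschitz in $a\in\cB$, such that $T_a^{-1}L_a$ is isotropic and $\Aut(T_a^{-1}L_a)=G$.
\end{lemma}

\begin{proof}
Choose $H_0$ in the given set so that $\Aut(K\cap H_0)$ has the least possible dimension and, subject to this, the least number of components. Let $A_a\xi=c_a+C_a^{1/2}\xi$, where $c_a$ and $C_a$ are the centroid and the covariance matrix of $L_a$. The body $A_a^{-1}L_a$ is isotropic. Put $G=\Aut(A_0^{-1}L_0)$.

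Let $\mu(a)$ be the collection of the moments of $A_a^{-1}L_a$ of order at most $N$. This is a Lipschitz map into a finite-dimensional orthogonal representation of $O(d)$. As $N$ grows, the stabilizers of $\mu(0)$ decrease to $G$, since a convex body is determined by its moments. A decreasing sequence of compact Lie groups is eventually constant, so we may fix $N$ for which the stabilizer is $G$.

The nearest point map $\pi$ onto the orbit $O(d)\mu(0)$ is smooth and equivariant in a tubular neighbourhood of this orbit. Using a local section of $O(d)\to O(d)/G$, write $\pi(\mu(a))=R_a\mu(0)$, with $R_a\in O(d)$ Lipschitz in $a$ near $0$. Set $T_a=A_aR_a$. An automorphism of $T_a^{-1}L_a$ fixes $R_a^{-1}\mu(a)$, hence also $\pi(R_a^{-1}\mu(a))=\mu(0)$. Thus $\Aut(T_a^{-1}L_a)\subseteq G$, and the choice of $H_0$ forces equality.
\end{proof}

Fix $\cB$, $G$ and $T_a$ as in the lemma. Call $a\in\cB$ {\it regular} if $T$ is differentiable at $a$ and $\Ha^{d-1}$-almost every point of $H_a\cap\bd K$ is a smooth point of $K$. By Rademacher's theorem and the coarea inequality, almost every $a$ is regular.

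At a regular $a$ we shall use the {\it adapted coordinates} $(T_a^{-1}\xi,z-a(\xi))$. In these coordinates, the given hyperplane is $H_0$, the body $L=L_0$ is isotropic, $\Aut(L)=G$, and the frames of the nearby sections $L_b$ take the form
$$T_b=\id+Y_b+o(|b|),$$
where $Y_b$ is an affine vector field that depends linearly on $b$. For almost every $\xi\in\bd L$, we write the outer normal of $K$ at $(\xi,0)$ as $(\nu(\xi),-\rho(\xi))$, where $|\nu|=1$. Then $\nu$ is the outer unit normal of $L$, and $\rho$ is bounded. The function $\rho$ is the normal velocity of the parallel sections. In particular, by dominated convergence, the derivative of their volume at $z=0$ equals $\int_{\bd L}\rho\,d\Ha^{d-1}$.

We say that $g\in G$ is {\it tame} at $a$ if there is a vector $c\in\R^d$ such that
$$\rho-\rho\circ g=\ip{\nu}{c}\qquad\text{almost everywhere on }\bd L.$$
The group $G$ acts continuously on $L^2(\bd L)$ and preserves the finite-dimensional space of the functions $\ip\nu c$. Hence {\it the elements that are tame at $a$ form a closed subgroup of $G$}.

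Now let $g\in G$ be an involution. Choose orthonormal coordinates $\xi=(x,y)\in\R^p\times\R^q$ with $g(x,y)=(x,-y)$, and assume $p,q\geq1$. Write $\nu=(\nu_x,\nu_y)$, let $D$ be the projection of $L$ onto $\R^p$, and let $S_x=\{y:(x,y)\in L\}$. For a function $f$, put $f_\pm=(f\pm f\circ g)/2$. The field
$$X_b=\tfrac12\,(Y_b-g\circ Y_b\circ g)$$
has the form $X_b(x,y)=(B_by,\ell_b(x))$, with $B_b$ linear and $\ell_b$ affine. The affine map $\id-Y_b+X_b$ commutes with $g$, so for small $b$ the body
$$M_b=(\id-Y_b+X_b)^{-1}T_b^{-1}L_b$$
is $g$-invariant. Its Hausdorff distance from $L$ is $O(|b|)$.

\begin{lemma}\label{l-variation}
For almost every $\xi\in\bd L$, the following hold.
\begin{enumerate}[i)]
\item For every affine function $b$,
\begin{equation}\label{eq-basic}
(b\rho)_-(\xi)=\ip{\nu(\xi)}{X_b(\xi)}.
\end{equation}
\item If $\xi_b\in\bd M_b$ and $\xi_b=\xi+O(|b|)$, then $\ip{\nu(\xi)}{\xi_b-\xi}=(b\rho)_+(\xi)+o(|b|)$.
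\item If $\xi$ lies over $\bd D$, then $\nu_y(\xi)=0$ and $\rho_-(\xi)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $(\xi,0)$ and $(g\xi,0)$ are smooth points of $K$. Let $\xi_b$ be as in $(ii)$; such points always exist. The point
$$\xi_b'=T_b(\id-Y_b+X_b)\xi_b=\xi_b+X_b(\xi)+o(|b|)$$
lies in $\bd L_b$. Applying (\ref{eq-smooth}) to $(\xi_b',b(\xi_b'))\in\bd K$, we get
$$\ip{\nu(\xi)}{\xi_b-\xi}=b(\xi)\rho(\xi)-\ip{\nu(\xi)}{X_b(\xi)}+o(|b|).$$
The left hand side does not change if $\xi,\xi_b$ are replaced by $g\xi,g\xi_b$. So $b\rho-\ip\nu{X_b}$ is even under $g$. Since $\ip\nu{X_b}$ is odd, $(i)$ and $(ii)$ follow.

By Fubini's theorem on $\bd D\times\R^q$, almost every $\xi=(x,y)$ over $\bd D$ satisfies $y\in\inte S_x$. The supporting hyperplane of $K$ at $(\xi,0)$ then contains $\{x\}\times S_x\times\{0\}$, and so it also supports $K$ at $(g\xi,0)$. This proves $(iii)$.
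\end{proof}

By $(iii)$, the involution $g$ is tame if and only if there is $c\in\R^q$ such that $\rho_-=\ip{\nu_y}c$ almost everywhere on the part of $\bd L$ over $\inte D$.

\subsection{Extension to first order}\label{sub-first}

\begin{proposition}\label{p-mirror}
For almost every $a\in\cB$, all mirror reflections in $G$ are tame at $a$.
\end{proposition}

\begin{proof}
The mirror reflections in $G$ have a countable dense subset, and the tame elements form a closed set. So it suffices to consider one mirror reflection $g$. Thus $q=1$, and
$$T_a^{-1}L_a=\{(x,y):x\in D_a,\ y^2\leq2\varphi_a(x)\},$$
where $\varphi_a$ is locally Lipschitz on $\inte D_a$. We call $\varphi_a$ the profile of this body. Let $\mathcal P$ be the space of polynomial vector fields of degree at most two on $\R^p$, and set
\begin{align*}
\Sigma_1&=\{a:\varphi_a\text{ is a polynomial of degree at most three}\},\\
\Sigma_2&=\{a:\alpha\nabla\varphi_a\in\mathcal P\text{ for some affine function }\alpha\neq0\}.
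\end{align*}
Both properties of the profile are preserved when an affine map commuting with $g$ is applied to the body. Discarding a null set, we may assume that $a$ is regular and is a thick point of each $\Sigma_i$ that contains it. We show that $g$ is tame at $a$.

Use adapted coordinates, write $\varphi$ for the profile of $L$, and regard $r=\rho_-/\nu_y$, on the graph $y=\sqrt{2\varphi(x)}$, as a function of $x\in\inte D$. Suppose that $r$ is not almost everywhere constant. If $\alpha$ is an affine function of $x$, then $X_\alpha=(yc_\alpha,\ell_\alpha(x))$ for some $c_\alpha\in\R^p$, and (\ref{eq-basic}) becomes
\begin{equation}\label{eq-r}
\alpha r=\ell_\alpha-\ip{\nabla\varphi}{c_\alpha}.
\end{equation}
The linear map $\alpha\mapsto c_\alpha$ goes from a space of dimension $p+1$ to $\R^p$, so it vanishes at some $\alpha_0\neq0$. Hence $r=\ell_{\alpha_0}/\alpha_0$. As $r$ is not constant, $\alpha r$ is affine only if $\alpha\in\R\alpha_0$. The kernel is therefore one-dimensional, and the map is onto. Now (\ref{eq-r}) gives $\alpha_0\nabla\varphi\in\mathcal P$.

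Fix an open ball $\Omega$ with closure in $\inte D\setminus\{\alpha_0=0\}$. Suppose that $t_j\downarrow0$ and that the affine functions $b_j$ converge to the coordinate function $y$. Let $\varphi_j$ be the profile of $M_{t_jb_j}$. Since $(y\rho)_+=y\rho_-$, Lemma \ref{l-variation} $(ii)$, applied to points with the same $x$-coordinate, yields
\begin{equation}\label{eq-second}
\frac{\varphi_j-\varphi}{t_j}\longrightarrow 2\varphi r\qquad\text{boundedly and almost everywhere in }\Omega.
\end{equation}

Assume first that $\alpha_0$ is constant. Then $r$ has degree one and, by (\ref{eq-r}), $\varphi$ is a polynomial of degree exactly three. Since $a$ is a thick point of $\Sigma_1$, we can choose $t_j,b_j$ so that all $\varphi_j$ have degree at most three. The limit in (\ref{eq-second}) has degree four, a contradiction.

Assume next that $\alpha_0$ is not constant, and take affine coordinates on $\R^p$ in which $\alpha_0=x_1$. Write $\partial_i\varphi=P_i/x_1$, with $\deg P_i\leq2$. For $i\geq2$, equality of the mixed derivatives gives $x_1\partial_1P_i-P_i=x_1\partial_iP_1$. Hence $x_1$ divides $P_i$, so $\partial_i\varphi$ is affine, and then $x_1$ divides $\partial_iP_1=x_1\partial_1\partial_i\varphi$. It follows that, on $\Omega$,
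$$\varphi=\kappa\log|x_1|+\text{a polynomial of degree at most two}.$$
Here $\kappa\neq0$, since otherwise (\ref{eq-r}) would make $1\cdot r$ affine. As $a$ is a thick point of $\Sigma_2$, we can arrange that $\alpha_j\nabla\varphi_j\in\mathcal P$, where the affine functions $\alpha_j$ have norm one and converge to some $\alpha\neq0$. The fields $\alpha_j\nabla(\varphi_j-\varphi)/t_j$ then lie in the finite-dimensional space $\mathcal P+\{\beta\nabla\varphi:\beta\text{ affine}\}$, which consists of rational fields. By (\ref{eq-second}), they converge in the sense of distributions to $2\alpha\nabla(\varphi r)$. So $\nabla(\varphi r)$ is rational. This is impossible, because it differs from $\kappa\log|x_1|\,\nabla r$ by a rational field, and $\nabla r\neq0$.
\end{proof}

\begin{proposition}\label{p-axis}
For almost every $a\in\cB$, all axial reflections in $G$ are tame at $a$.
\end{proposition}

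\begin{proof}
For $d=2$ this is Proposition \ref{p-mirror}, so let $d\geq3$. In each family of parallel hyperplanes, those giving a section of maximal volume form a closed interval, possibly a point. Discarding a null set, we may assume that $H_a$ is not an endpoint of such an interval, that $a$ is regular, and that all mirror reflections in $G$ are tame at $a$. We use adapted coordinates.

Let $g\in G$ be an axial reflection, so that $p=1$ and $q\geq2$. Applying (\ref{eq-basic}) to $b=1$, $b=x$ and $b=\ip ye$, where $e\in\R^q$, we obtain
\begin{gather}
\rho_-=\ip y{v_1}\nu_x+\ip{\nu_y}{l_1(x)},\qquad x\rho_-=\ip y{v_2}\nu_x+\ip{\nu_y}{l_2(x)},\label{eq-odd}\\
\ip ye\rho_+=\ip y{Be}\nu_x+\ip{\nu_y}{C(x)e}.\label{eq-even}
\end{gather}
Here the vectors $v_1,v_2$ and the matrix $B$ are constant, while the vectors $l_1(x),l_2(x)$ and the matrix $C(x)$ are affine in $x$. With $v(x)=xv_1-v_2$ and $P(x)=l_2(x)-xl_1(x)$, (\ref{eq-odd}) gives
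\begin{equation}\label{eq-W}
\ip y{v(x)}\nu_x=\ip{\nu_y}{P(x)}.
\end{equation}
For almost every $x\in\inte D$, these identities hold almost everywhere on $\bd S_x$. There, $\nu_y$ is an outer normal of $S_x$, and $\ip{\nu_y}y$ is at least the distance from $(x,0)$ to $\bd L$, which is positive. Note also that a non-zero homogeneous polynomial in $y$ vanishes only on a null subset of $\bd S_x$.

If $P\equiv0$, then $l_1$ is constant. Moreover, by (\ref{eq-W}), either $v_1=0$ or $\nu_x=0$ almost everywhere over $\inte D$. So $g$ is tame by (\ref{eq-odd}). From now on, assume that $P\not\equiv0$.

\medskip
\noindent{\it Step 1. For almost every $x\in\inte D$, there is a number $\lambda(x)$ such that $\rho_+=\lambda(x)\nu_x$ almost everywhere on $\bd S_x$.}

Fix $x$ as above with $P=P(x)\neq0$, and omit it from the notation. By (\ref{eq-W}), $\nu_x\neq0$ on a subset of $\bd S_x$ of positive measure. Define $\Lambda:\R^q\times\R\to\R^q$ by $\Lambda(e,t)=Ce+tP$. By (\ref{eq-even}) and (\ref{eq-W}),
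\begin{equation}\label{eq-Lambda}
\ip{\nu_y}{\Lambda(e,t)}=\ip ye\rho_+-\ip y{Be-tv}\nu_x.
\end{equation}
Let $(e_0,t_0)$ be a non-zero element of the kernel of $\Lambda$. Then $e_0\neq0$, and $\ip y{e_0}\rho_+=\ip y{f_0}\nu_x$, where $f_0=Be_0-t_0v$. It suffices to show that $f_0\in\R e_0$.

Suppose not. With $\psi=\nu_x/\ip y{e_0}$, we have $\nu_x=\ip y{e_0}\psi$ and $\rho_+=\ip y{f_0}\psi$. Hence
\begin{equation}\label{eq-psi}
|\psi|\,\big(|\ip y{e_0}|+|\ip y{f_0}|\big)\quad\text{is bounded},
\end{equation}
and (\ref{eq-Lambda}) becomes
$$\ip{\nu_y}{\Lambda(e,t)}=\psi\,\big(\ip ye\ip y{f_0}-\ip y{Be-tv}\ip y{e_0}\big).$$
If $\Lambda(e,t)=0$, the quadratic form on the right vanishes on a set of positive measure, hence identically, and this forces $e\in\R e_0$. So the kernel of $\Lambda$ is one-dimensional and $\Lambda$ is onto. Consequently, every coordinate of $\nu_y$ is $\psi$ times a quadratic form, and $\ip{\nu_y}y=\psi\,\Theta(y)$ for some cubic form $\Theta$. By (\ref{eq-psi}) and the lower bound for $\ip{\nu_y}y$, there is $c>0$ with
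$$|\Theta(y)|\geq c\,\big(|\ip y{e_0}|+|\ip y{f_0}|\big)$$
almost everywhere, and hence everywhere, on $\bd S_x$. Thus the odd function $\Theta$ has no zero in the complement of a subspace of codimension two. This is absurd, since that complement is connected and symmetric.

\medskip
\noindent{\it Step 2. The function $\lambda$ agrees almost everywhere with a rational function.}

By Step 1, (\ref{eq-even}) reads
\begin{equation}\label{eq-lambda}
\ip{\nu_y}{Ce}=\ip y{(\lambda-B)e}\nu_x.
\end{equation}
Together with (\ref{eq-W}), this shows that the linear field $y\mapsto\ip yv\,Ce-\ip y{(\lambda-B)e}P$ is tangent on $\bd S_x$. By the divergence theorem its trace is zero, that is,
$$\lambda(x)\ip e{P(x)}=\ip{v(x)}{C(x)e}+\ip{Be}{P(x)}.$$
It remains to choose $e$ with $\ip eP\not\equiv0$.

\medskip
\noindent{\it Step 3. The reflection $g$ is tame.}

By Step 2, either $\lambda(x)-B$ is invertible for almost every $x$, or $\lambda$ is almost everywhere equal to one eigenvalue of $B$.

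In the first case, (\ref{eq-lambda}) shows that $C(x)$ is invertible and that $\nu_y=\nu_xAy$ on $\bd S_x$, for an invertible matrix $A=A(x)$. The fields $y\mapsto JAy$, with $J$ skew-symmetric, are then tangent on $\bd S_x$. By Lemma \ref{l-flow}, $\Aut(S_x)$ has dimension $q(q-1)/2$, so $S_x$ is an ellipsoid $\{\ip{Qy}y\leq1\}$. Since $Ay$ is parallel to $Qy$ for all $y$, the matrix $A$ is a multiple of $Q$. Hence $\nu_x/\ip{\nu_y}y$ is constant on $\bd S_x$. This quotient equals $\partial_x\log N(x,y)$, where $N(x,\cdot)$ is the gauge function of $S_x$. As $N$ is locally Lipschitz, all the ellipsoids $S_x$, $x\in\inte D$, are dilates of one another. Therefore $g$ is a product of $q$ mirror reflections of $L$. These are tame, and so is $g$.

In the second case, $\rho_+=\lambda\nu_x$ over $\inte D$, with $\lambda$ constant. If the slice over an endpoint of $D$ has positive measure, then (\ref{eq-even}) gives $\rho_+y=\nu_xB^{\mathsf T}y$ almost everywhere on it, with $\nu_x=\pm1$. So $B$ is scalar, hence equal to $\lambda\id$, and $\rho_+=\lambda\nu_x$ on that slice too. It follows that
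$$\int_{\bd L}\rho\,d\Ha^{d-1}=\int_{\bd L}\rho_+\,d\Ha^{d-1}=\lambda\int_{\bd L}\nu_x\,d\Ha^{d-1}=0.$$
By concavity, $L$ has maximal volume among the parallel sections. By the choice of $a$, so do the nearby parallel sections on both sides. Thus $K$ is a cylinder near $H_a$, which means that $\rho=\ip\nu c$ for a constant vector $c$. Again, $g$ is tame.
\end{proof}

\subsection{Extension to a slab}

Write $f_a(\xi,z)=z-a(\xi)$, and identify $H_a$ with $\R^d$ by means of the coordinate $\xi$.

\begin{proposition}\label{p-slab}
Let $g\in G$ be an axial or a mirror reflection. There are $\varepsilon>0$ and affine involutions $g_a$ of $\Rn$, defined and continuous for $a$ near $0$, with the following properties. The map $g_a$ extends the involution $T_agT_a^{-1}$ of $H_a$ and has the same direction space, $f_a\circ g_a=f_a$, and $g_a$ maps $K\cap\{|f_a|<\varepsilon\}$ onto itself.
\end{proposition}

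\begin{proof}
Let $p$ and $q$ be the dimensions of the fixed subspace and of the direction space of $g$. Let $\mathcal V(a)$ be the compact set of the direction spaces of the involutions $T_a\gamma g\gamma^{-1}T_a^{-1}$, $\gamma\in G$. Fix a $q$-dimensional subspace $V\subseteq\R^d$ and an affine function $b$ whose linear part vanishes on $V$. Let $\delta(a)$ be the distance from $V$ to $\mathcal V(a)$ in the Grassmannian. This is a Lipschitz function, and we claim that
\begin{equation}\label{eq-gronwall}
\delta(a+b)\leq e^{C|b|}\delta(a),\qquad a,\ a+b\in\cB.
\end{equation}
Here and below, $C$ denotes constants that depend only on the family $T$.

Let $a$ be a regular point for which the conclusions of Propositions \ref{p-mirror} and \ref{p-axis} hold. Let $V'\in\mathcal V(a)$ be nearest to $V$, and let $g'$ be the corresponding involution of $L_a$. Decompose $b=b_++b_-$ with respect to $g'$. Since $\xi-g'\xi\in V'$ for all $\xi$, we have $|b_-|\leq C|b|\delta(a)$. Pass to adapted coordinates. As $g'$ is tame, $\rho_-=\ip\nu c$ for some $c\in V'$. By (\ref{eq-basic}), the affine field $Z=X_{b_+}-b_+c$ is tangent on $\bd L$. Hence $\exp(tZ)\in G$, and the linear part of
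$$T_{tb}\exp(-tZ)=\id+t\,(Y_{b_+}-X_{b_+}+b_+c)+t\,Y_{b_-}+o(t)$$
carries $V'$ to a member of $\mathcal V(a+tb)$. The linear part of the field in parentheses maps $V'$ into itself, and $Y_{b_-}$ has norm at most $C|b_-|$. Therefore
$$\delta(a+tb)\leq\delta(a)+C|t|\,|b|\,\delta(a)+o(t).$$
This holds for almost every $a$. By Fubini's theorem and Gronwall's inequality, (\ref{eq-gronwall}) holds on almost every line parallel to $b$. By continuity, it holds on all of them.

Now fix $a$ near $0$, and let $V$ be the direction space of $T_agT_a^{-1}$. Choose orthonormal coordinates $\xi=(x,y)$ with $V=\{x=0\}$, and replace $z$ by $f_a$. Let $b$ range over the affine functions of $x$ with $|b|<\varepsilon$, where $\varepsilon$ is small and independent of $a$. By (\ref{eq-gronwall}), each $L_{a+b}$ has a reflection with direction space $V$. In other words, there is an affine map $m_b:\R^p\to\R^q$ such that every slice $\{y:(x,y,b(x))\in K\}$ is symmetric about $m_b(x)$. For $x$ in a small ball $\Omega$ about $0$, all these slices meet $\inte K$, and $m_b(x)$ is the centroid of the slice. In particular, $m_b$ is continuous in $b$.

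If $\alpha$ is a non-constant affine function with a zero in $\Omega$, then $m_{b+t\alpha}-m_b$ vanishes on $\Omega\cap\{\alpha=0\}$. It is therefore $\alpha$ times a constant vector. Take a basis $\alpha_0,\dots,\alpha_p$ of the affine functions on $\R^p$ so close to $x_1$ that this remark applies to all $\alpha_i$ and all $\alpha_i+\alpha_j$. Write $b=\sum t_i\alpha_i$ and $m_b=\sum\alpha_i\,w_i(t)$, with $w_i(t)\in\R^q$. For $i\neq j$, the remark gives
$$\partial_jw_i=0,\qquad(\partial_i+\partial_j)(w_i-w_j)=0$$
in the sense of distributions. So all the $\partial_iw_i$ are equal. Since $p\geq1$, their common value is independent of every variable, that is, it is a constant $c\in\R^q$. We conclude that $m_b=m_0+bc$. The involution
$$g_a(x,y,z)=(x,\ 2m_0(x)+2zc-y,\ z)$$
has the required properties, as one sees by taking $b$ constant. Finally, on a fixed neighbourhood of the origin, $g_a$ reflects a point $w$ in the centroid of the section of $K$ through $w$ parallel to the direction space of $g_a$. Hence $g_a$ is continuous in $a$.
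\end{proof}

\subsection{From local to global symmetries}

\begin{proposition}\label{p-global}
There is a non-empty open set $\cM$ of hyperplanes meeting $\inte K$ such that, for $H\in\cM$, every affine vector field that is tangent on a neighbourhood of $H\cap\bd K$ is tangent on all of $\bd K$.
\end{proposition}

\begin{proof}
For $w\in\bd K$, let $\fg_w$ be the vector space of the affine fields that are tangent on some neighbourhood of $w$. Then $\fg_{w'}\supseteq\fg_w$ for $w'$ near $w$. Call $w$ {\it steady} if equality holds for all $w'$ near $w$. The steady points form an open set. They are dense, since a point that maximizes $\dim\fg_w$ in an open subset of $\bd K$ is steady.

For a hyperplane $H$ meeting $\inte K$, let $\fh(H)$ be the intersection of the spaces $\fg_w$ over the steady points $w\in H\cap\bd K$. (An empty intersection is the space of all affine fields.) Finitely many of these points already give the same intersection, and every hyperplane close to $H$ meets $\bd K$ close to each of them. Hence $\fh(H')\subseteq\fh(H)$ for $H'$ near $H$. Choose $H_0$ for which $\fh_0=\fh(H_0)$ has the least dimension. Then $\fh(H)=\fh_0$ on an open neighbourhood $\cM$ of $H_0$. It suffices to prove that every $X\in\fh_0$ is tangent on $\bd K$.

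Let $W$ be the closure of the set of steady points $w$ with $X\notin\fg_w$. By the density of the steady points, $X$ is tangent on $\bd K\setminus W$. Suppose that $W\neq\emptyset$. We make two observations. First,
\begin{equation}\label{eq-star}
\text{a hyperplane $H$ that meets $\inte K$ and has $\fh(H)\subseteq\fh_0$ does not meet $W$.}
\end{equation}
Otherwise, a small translate $H'$ of $H$ would satisfy $X\notin\fh(H')\subseteq\fh_0$, contrary to minimality. Second, let $\phi_t$ be the flow of $X$. By Lemma \ref{l-flow}, a trajectory that starts in $\bd K\setminus W$ remains in $\bd K$ until it reaches $W$, and before that time the flow identifies neighbourhoods of its points in $K$. If it starts at a steady point $w$, it therefore consists of steady points until it reaches $W$, and $\fg_{\phi_tw}=\fg_w$ by local constancy.

\medskip
\noindent{\it Step 1. For almost every $H$ near $H_0$, no trajectory through $H\cap\bd K$ ever meets $W$.}

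Let $f_0$ be an affine function on $\Rn$ with zero set $H_0$. By (\ref{eq-star}), the set
$$\mathcal C=\{f\text{ affine}:ff_0>0\text{ on }W\}$$
is an open convex cone in $\R^{n+1}$ that contains $f_0$. Let $\mathcal N$ consist of the non-smooth boundary points of $\mathcal C$ and of the affine functions that vanish on an $(n-1)$-dimensional face of $K$. There are at most countably many such faces, so $\Ha^n(\mathcal N)=0$. The map $(f,t)\mapsto f\circ\phi_t$ is locally Lipschitz, so the image of $\mathcal N\times\R$ has Lebesgue measure zero. Take $f\in\mathcal C$ outside this image, with $H=\{f=0\}\in\cM$.

Suppose that $\tau>0$ is the first time at which $\phi_\tau(H\cap\bd K)$ meets $W$; negative times are treated in the same way. For $0\leq t\leq\tau$, the set $\phi_t(K\cap H)$ is an $(n-1)$-dimensional convex subset of $K$, whose relative boundary lies in $\bd K$. Since $\phi_tH$ contains no $(n-1)$-dimensional face of $K$, it meets $\inte K$, and therefore
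$$\phi_tH\cap\bd K=\phi_t(H\cap\bd K).$$
It follows that $f\circ\phi_{-t}\in\mathcal C$ for $0\le t<\tau$, and that $f\circ\phi_{-\tau}\in\bd\mathcal C$. Distinct zeros of $f\circ\phi_{-\tau}$ in $W$ give distinct supporting hyperplanes of $\mathcal C$ at this point. As the point is smooth, $\phi_\tau H$ meets $W$ exactly once.

Write $\fh_0=\bigcap_i\fg_{w_i}$, with finitely many steady points $w_i\in H\cap\bd K$. This set has no isolated points, so after moving the $w_i$ slightly within it, we may assume that $\phi_\tau w_i\notin W$. The points $\phi_\tau w_i$ are then steady, with $\fg_{\phi_\tau w_i}=\fg_{w_i}$. Hence $\fh(\phi_\tau H)\subseteq\fh_0$, which contradicts (\ref{eq-star}).

\medskip
\noindent{\it Step 2. Conclusion.}

Take two distinct hyperplanes $H,H'\in\cM$ as in Step 1. The closed convex hull of the trajectories through $(H\cup H')\cap\bd K$ is a convex body contained in $K$ and invariant under the flow. Choose coordinates in which this body is isotropic. Then $0\in\inte K$, and $X$ is a non-zero skew-symmetric linear map. Its kernel has codimension at least two, so some hyperplane $u^\perp$ contains both $\ker X$ and a point of $W$. Write $u=Xu'$.

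Let $w_i\in H\cap\bd K$ be steady points with $\fh_0=\bigcap_i\fg_{w_i}$. The function $t\mapsto\ip{u'}{\phi_tw_i}$ is almost periodic, so it is not strictly monotone. Its derivative $-\ip u{\phi_tw_i}$ must therefore vanish at some time. Thus $u^\perp$ meets the trajectory of every $w_i$, and $\fh(u^\perp)\subseteq\fh_0$. This again contradicts (\ref{eq-star}). Hence $W=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Apply Lemma \ref{l-frames} to the set $\cM$ of Proposition \ref{p-global}, and let $\cU=\{H_a:a\in\cB\}$. Any point of $\cB$ is the center of a smaller ball with the same properties, so it suffices to consider $H_0$. An axial or mirror reflection of $L_0$ has the form $T_0gT_0^{-1}$, with $g\in G$. Let $g_a$ be given by Proposition \ref{p-slab}. We must show that $g_0$ belongs to $\Gamma=\Aut(K)$.

For small $a$, the map $g_ag_0$ sends $O=\bd K\cap\{|z|<\varepsilon/2\}$ into $\bd K$, and it tends to the identity as $a\to0$. We claim that $g_ag_0\in\Gamma$ for all small $a$. The argument is that of Cartan's closed subgroup theorem. Let $\mathfrak m$ be a complement of the Lie algebra of $\Gamma$ in the space of affine fields. If the claim fails along a sequence $a_j\to0$, then $g_{a_j}g_0=\gamma_j\exp Z_j$, where $\gamma_j\in\Gamma$, $Z_j\in\mathfrak m\setminus\{0\}$ and $Z_j\to0$. The maps $\exp Z_j$ send $O$ into $\bd K$. By (\ref{eq-smooth}), any limit point of $Z_j/|Z_j|$ is tangent on $O$. By Proposition \ref{p-global} and Lemma \ref{l-flow}, this non-zero element of $\mathfrak m$ lies in the Lie algebra of $\Gamma$, a contradiction.

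So $g_a=\gamma_ag_0$ with $\gamma_a\in\Gamma$, and $f_a\circ g_a=f_a$ gives $f_a\circ g_0=f_a\circ\gamma_a$. The functions $sf_a$, with $s>0$ and $a$ small, fill an open subset of the space of affine functions on $\Rn$. Every $\Gamma$-invariant polynomial on that space takes the same value at $f$ and at $f\circ g_0$, for $f$ in this open set, and hence for all $f$. Since invariant polynomials separate orbits, $f\circ g_0$ lies in the $\Gamma$-orbit of $f$ for every affine $f$. In particular, $\max_Kf\circ g_0=\max_Kf$ for all $f$. Thus $g_0K=K$.
\end{proof}

\section{Bodies with symmetric sections}

Throughout this section, $\cU$ is the set given by Theorem \ref{thm-main}, and $u$ denotes a normal vector of a hyperplane $H\in\cU$. Theorem \ref{thm-mirror} will follow from the next statement by induction.

\begin{proposition}\label{p-step}
Let $K$ be a convex body in $\Rn$ and let $1\leq k\leq n-2$.
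\begin{enumerate}[i)]
\item If every hyperplane section of $K$ is an affine body of $k$-revolution, then so is $K$.
\item If every hyperplane section of $K$ is an ellipsoid or a body of $k$-revolution, then so is $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put the origin at the centroid of $K$, and let $Q$ be the inverse of its covariance matrix. Then $\Aut(K)$ preserves the form $\ip{Q\,\cdot}{\cdot}$. By Lemma \ref{l-blocks}, the mirror directions of $K$ are the non-zero vectors of finitely many subspaces $E_1,\dots,E_s$.

$(i)$ Choose $H\in\cU$ so that $u^\perp$ contains no $E_i$. By assumption, there is a subspace $F\subseteq u^\perp$ of dimension $n-1-k\geq1$ whose non-zero vectors are mirror directions of $K\cap H$. By Theorem \ref{thm-main}, they are mirror directions of $K$, so $F\subseteq E_i\cap u^\perp$ for some $i$. Hence $\dim E_i\geq n-k$, which is the assertion.

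$(ii)$ Suppose that $K$ is not an ellipsoid, so that each $E_i$ is a proper subspace. Let $\mathcal F$ be the finite family of the non-zero intersections of the $E_i$ with the eigenspaces of $Q$. Consider the vectors $Qv-\ip{Qv}vv$, where $v\in\bigcup E_i$ is a unit vector that is not an eigenvector of $Q$. Their directions form a set of dimension at most $n-2$ in the sphere. So we can choose $H\in\cU$ such that $u$ is parallel to none of them, and such that $u^\perp$ contains no $E_i$ and no member of $\mathcal F$.

The section $K\cap H$ is not an ellipsoid, since otherwise the argument of $(i)$ would give $\dim E_i=n$ for some $i$. Hence there is a subspace $F\subseteq E_i\cap u^\perp$ of dimension $n-1-k$ whose non-zero vectors are directions of orthogonal mirror reflections of $K\cap H$. For a unit vector $v\in F$, this reflection is the restriction of the map
$$w\mapsto w-2\,\frac{\ip{Qv}w}{\ip{Qv}v}\,v.$$
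It is an isometry of $H$ only if $Qv\in\spn\{v,u\}$. By the choice of $u$, the vector $v$ is an eigenvector of $Q$. Thus $F\subseteq E\cap u^\perp$ for some $E\in\mathcal F$, and $\dim E\geq n-k$. The mirror reflections of $K$ with directions in $E$ are orthogonal, and they generate $O(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-mirror}]
An $m$-dimensional body has a mirror reflection exactly when it is an affine body of $(m-1)$-revolution, and likewise in the orthogonal case. The ``only if'' parts follow by applying Proposition \ref{p-step}, with $k=m-1$, to the sections of dimensions $m+1,\dots,n-1$ and finally to $K$.

Conversely, suppose that $K$ is invariant under $O(E)$, with $\dim E=n-m+1$. Every $m$-dimensional flat is parallel to a non-zero vector $v\in E$, and the orthogonal reflection in $v^\perp$ preserves both $K$ and the flat. The affine case follows by applying an affine map, and the case of ellipsoids is clear.
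\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-axis}]
Let $K$ be invariant under $SO(E_1)\times SO(E_2)$, where $E_2=E_1^\perp$, and let $H$ be a hyperplane with normal $u_1+u_2$, $u_i\in E_i$. Choose one-dimensional subspaces $l_i\subseteq E_i$ containing $u_i$. The orthogonal reflection in $l_1+l_2$ preserves $K$ and $H$, and induces an axial reflection of $K\cap H$. This proves the ``if'' parts, the case of ellipsoids being clear.

$(i)$ Assume that every hyperplane section has an axial reflection. We may suppose that $K$ is isotropic and is not a ball. Let $\Gamma=\Aut(K)\subseteq O(n)$, with Lie algebra $\fg$. By Theorem \ref{thm-main}, every $u$ in some open subset of $\Rn$ lies in a two-dimensional subspace $\Pi$ such that the orthogonal reflection $R_\Pi$ in $\Pi$ belongs to $\Gamma$. A compact Lie group has only finitely many conjugacy classes of involutions, since nearby involutions are conjugate. Hence $\Gamma\Pi$ has positive measure for one of these planes $\Pi$. By Sard's theorem, applied to the map $\Gamma\times\Pi\to\Rn$, there is a unit vector $e_1\in\Pi$ with $\fg e_1+\Pi=\Rn$. Complete it to an orthonormal basis $e_1,e_2$ of $\Pi$.

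Write $\fg=\mathfrak k\oplus\mathfrak p$, where the elements of $\mathfrak k$ commute with $R_\Pi$ and those of $\mathfrak p$ anticommute with it. Then $\mathfrak pe_1=\Pi^\perp$. The subalgebra $\mathfrak k$ annihilates $\Pi$. Otherwise $\fg e_1=e_1^\perp$, the group $\Gamma$ would be transitive on the sphere, and $K$ would be a ball. For $X,Y\in\mathfrak p$, we have $[X,Y]\in\mathfrak k$, and so
$$0=\ip{[X,Y]e_1}{e_2}=\ip{Xe_1}{Ye_2}-\ip{Ye_1}{Xe_2}.$$
This shows that $Xe_1\mapsto Xe_2$, $X\in\mathfrak p$, is a well-defined symmetric operator on $\Pi^\perp$. If $v$ is an eigenvector with eigenvalue $s$, then the element $X\in\mathfrak p$ with $Xe_1=v$ generates the rotations of $\spn\{v,e_1+se_2\}$. Thus $\Pi^\perp$ is spanned by vectors that lie in blocks meeting $\Pi$ non-trivially. By Lemma \ref{l-blocks}, there are at most two such blocks. If there is one, it has dimension at least $n-1$. If there are two, they are orthogonal and span $\Rn$. In both cases, $K$ is a body of double revolution.

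$(ii)$ Assume that the axial reflections are orthogonal and that $K$ is not an ellipsoid. Choose coordinates in which $K$ is isotropic, and write the original scalar product as $\ip{A\,\cdot}{\cdot}$. By the proof of $(i)$, we have an orthogonal decomposition $\Rn=E_1\oplus E_2$, where $E_2$ is a block and $E_1$ is either a block or a line. Write $w=w_1+w_2$ for the corresponding decomposition of a vector. Every element of $\Gamma$ permutes the blocks, so it either preserves $E_1$ and $E_2$ or interchanges them.

Let $H\in\cU$, with $u_1,u_2\neq0$ and $|u_1|\neq|u_2|$. The $A$-orthogonal axial reflection of $K\cap H$ extends to some $R_\Pi\in\Gamma$ with $u\in\Pi$. Since $|u_1|\neq|u_2|$, this map cannot interchange $E_1$ and $E_2$. So it fixes $u_1$ and $u_2$, and $\Pi=\spn\{u_1,u_2\}$. The axis of the section is then parallel to
$$w=|u_2|^2u_1-|u_1|^2u_2.$$
It is $A$-orthogonal to the direction space $\Pi^\perp$, which means that
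\begin{equation}\label{eq-A}
Aw\in\spn\{w_1,w_2\}.
\end{equation}
The map $u\mapsto w$ induces a continuous involution of the set of directions outside $E_1\cup E_2$. Hence (\ref{eq-A}) holds for all $w$ in an open set. The condition that the $E_2$-component of $Aw$ be parallel to $w_2$ is polynomial, so it holds for all $w$. As $\dim E_2\geq2$, it follows that $A$ maps $E_1$ into itself and is scalar on $E_2$. If $\dim E_1\geq2$, the same argument shows that $A$ is scalar on $E_1$; if $\dim E_1=1$, this is automatic. Therefore $SO(E_1)\times SO(E_2)$ acts by isometries of the original scalar product, and $K$ is a body of double revolution.
\end{proof}

\end{document}
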